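\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\D{\mathbb D}
\def\cE{\mathcal E}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{A sharp Lipschitz threshold for the cover time\\ of planar domains with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Run simple random walk on the lattice approximation $V_N$, of mesh $1/N$, of a simply connected planar Lipschitz domain, with free boundary. It has been conjectured that the cover time $\tau_N$ behaves as for wired boundary: $\sqrt{\pi\tau_N/|V_N|}$ should be tight around $2\log N-\frac12\log\log N$.

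We prove the conjecture when the Lipschitz constant $L$ of the boundary, finitely many corners excepted, is less than $1$, and we disprove it for every $L\ge1$. For $L>1$ even the leading constant $4/\pi$ can fail. The largest possible limit of $\tau_N/(|V_N|\log^2N)$ is exactly $1/(\pi\lambda(1-\lambda))$, where $\lambda=\frac2\pi\arctan L$. The threshold comes from a phase transition of a two-type reducible branching random walk, whose types are boundary boxes and interior boxes.
\end{abstract}

\section{Introduction}

The square root of the local time of a planar random walk is close to a log-correlated field, and the cover time is the moment at which the minimum of this field leaves zero. Such extremes are usually analysed by viewing nested boxes as the particles of a branching random walk.

A reflecting boundary creates two kinds of particles. A box that touches the boundary contains boxes of both kinds, while an interior box contains only interior boxes. The branching structure is therefore \emph{reducible}. For two-type reducible branching Brownian motion, Belloum and Mallein \cite{BM21} described three phases, and Ma and Ren \cite{MR} treated the curves between them. A smooth reflecting boundary turns out to lie exactly on one of these curves. We adapt the localization argument of \cite{MR} for that curve, and use it to find how rough a boundary can be before it changes the cover time.

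\subsection{Periodic and wired boundary}

Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that the torus $(\mathbb Z/N\mathbb Z)^2$ is covered in $(\frac4\pi+o(1))N^2\log^2N$ steps. Bramson and Zeitouni \cite{BZ09} conjectured that the square root of the normalized cover time is tight after centering. The second order term was studied by Ding \cite{Ding}, and identified by Belius and Kistler \cite{BK} for Brownian motion and by Abe \cite{Abe} for the walk. Belius, Rosen and Zeitouni \cite{BRZ} proved tightness on the sphere. Limit laws are now known for wired domains (Louidor and Saglietti \cite{LS26}), the discrete torus (Zhou \cite{Zhou}) and the Brownian torus (Dembo, Rosen and Zeitouni \cite{DRZ}).

For a planar domain $U$ put
\[
U_N=\{x\in\mathbb Z^2:\dist(x,\mathbb R^2\setminus NU)>1\},\qquad n=\log N,\qquad a_N=2n-\tfrac12\log n .
\]
The wired graph $\widehat U_N$ is obtained by adding the outer boundary of $U_N$ and contracting it to one vertex. Let $T_N$ be its cover time by the continuous-time walk with unit edge rates started from that vertex. By \cite[Theorem A]{LS24}, if $U\ni0$ is bounded by disjoint rectifiable curves, then
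\begin{equation}\label{eq:wired}
\sqrt{4\pi T_N/|\widehat U_N|}-a_N\quad\text{is tight.}
\end{equation}
In particular, the centering does not depend on the shape of a wired boundary.

\subsection{Free boundary}

Throughout, $D$ is a bounded simply connected Lipschitz domain and $V=V_N$ is the largest connected component of $D_N$. Let $\tau_N$ be the number of steps that simple random walk on the graph $V_N$ needs to visit every vertex. The starting vertex is arbitrary. Louidor and Saglietti \cite[Section 1.1]{LS24} record the conjecture that \eqref{eq:wired} persists for free boundary, a case outside the reach of their proof. In discrete time it reads
\begin{equation}\label{eq:conj}
\sqrt{\pi\tau_N/|V_N|}-a_N\quad\text{is tight.}
\end{equation}
Some regularity is clearly needed, since an outward cusp can make resistances polynomial in $N$. In a Lipschitz domain all resistances are $O(\log N)$, as on the torus.

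\begin{definition}
Let $L(D)$ be the infimum of the numbers $M$ such that $\partial D$ can be cut into finitely many arcs, each of which is the graph of an $M$-Lipschitz function in some orthonormal coordinates.
\end{definition}

Thus $L(D)$ is at most the usual local Lipschitz constant. It vanishes for convex domains, for polygons, and for piecewise $C^1$ domains without cusps.

\subsection{Main results}

\begin{theorem}[Lipschitz constant less than one]\label{thm:sub}
If $L(D)<1$, then \eqref{eq:conj} holds. Moreover, the last visited vertex $x_N$ satisfies
\[
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\P\big(\dist(x_N/N,\partial D)\le\varepsilon\big)=0 .
\]
\end{theorem}

For $L\ge0$ let $\lambda(L)=\max\{\frac12,\frac2\pi\arctan L\}$ and
\[
c_*(L)=\frac1{\pi\lambda(L)(1-\lambda(L))}.
\]
This function equals $4/\pi$ on $[0,1]$, and increases strictly to infinity on $[1,\infty)$.

\begin{theorem}[Lipschitz constant greater than one]\label{thm:super}\leavevmode
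\begin{enumerate}[(i)]
\item For every $D$ and $\varepsilon>0$, with probability tending to one,
\[
\frac4\pi-\varepsilon\le\frac{\tau_N}{|V_N|\log^2N}\le c_*(L(D))+\varepsilon .
\]
\item For every $L>1$ there is a domain with $L(D)=L$ for which $\tau_N/(|V_N|\log^2N)\to c_*(L)$ in probability.
\end{enumerate}
\end{theorem}

\begin{theorem}[Lipschitz constant equal to one]\label{thm:crit}
There is a domain with $L(D)=1$ for which $\sqrt{\pi\tau_N/|V_N|}-2\log N\to+\infty$ in probability along a subsequence.
\end{theorem}

So \eqref{eq:conj} holds for all domains with $L(D)\le L$ if and only if $L<1$. The constant $4/\pi$ is correct for all of them if and only if $L\le1$.

\begin{remark}
The counterexamples do not use the corners allowed in the definition of $L(D)$. Near every point, their boundary is a Lipschitz graph with constant at most $L+\varepsilon$, for any $\varepsilon>0$.
\end{remark}

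\begin{remark}
The lower bound in Theorem \ref{thm:sub} concerns the interior and holds for every $D$. We deduce it from \eqref{eq:wired} for a disc. The geometry enters through the upper bound, which has two ingredients. Lemma \ref{lem:local} follows the argument of \cite[Lemmas 5.1 and 5.3]{MR}, with weights coming from the Riemann map. Proposition \ref{prop:upper} converts estimates for the Gaussian free field into estimates for the cover time, with a bounded error. It splits the walk into two phases, as in \cite{CLS,LS24}, but needs no information on how the unvisited vertices cluster.
\end{remark}

\begin{question}
What is the second order term for the domains of Theorem \ref{thm:super}(ii)? The jump found in \cite{MR} suggests that the coefficient of $\log\log N$ does not tend to $-\frac12$ as $L\downarrow1$.
\end{question}

\paragraph{Notation convention.}
Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on $D$, but not on $N$. We write $\bar F$ for the average of a function $F$ on $V$, and $m(j)=2j-\frac34\log j$. Note that $a_N=m(n)+\frac14\log n$.

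\subsection{Heuristics}

This subsection is not used in the proofs. Measure time by the logarithm of the scale, and call boundary boxes type $1$ and interior boxes type $2$. Let $\beta$ and $\sigma^2$ be the branching rate and the variance of type $1$, relative to those of type $2$. When $\beta<1$, type $2$ dominates if $\beta\sigma^2<1$ and type $1$ dominates if $\beta\sigma^2>1$, see \cite{BM21}.

\paragraph{A smooth boundary.}
The boundary has half the dimension of the interior, and reflection doubles the variance. Hence $(\beta,\sigma^2)=(\frac12,2)$, which lies on the curve $\mathscr B_{I,II}=\{\beta\sigma^2=1,\ \beta<1\}$ of \cite{MR}. There the two types have the same speed. Once type $1$ is kept below a linear barrier, a change of type at time $s$ has a weight of order $s^{-3/2}$. This is summable, so extremal particles change type at a bounded time. For the walk, this says that the last vertex is far from the boundary.

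\paragraph{A rough boundary.}
Let $f$ be the Riemann map from the unit disc $\D$ onto $D$. Suppose that, along a subset of the circle of dimension $\rho$, it maps arcs of length $r$ to arcs of diameter $r^\delta$. The free field is conformally invariant, so $(\beta,\sigma^2)=(\frac\rho{2\delta},\frac2\delta)$. A Lipschitz constant $\tan(\pi\lambda/2)$ allows $(f')^{1/\lambda}$ to be any function with positive real part, and this allows $\delta=1-\lambda(1-\rho)$. The supremum of $\beta\sigma^2=\rho/\delta^2$ over $\rho\le1$ equals $1$ if $\lambda\le\frac12$. Otherwise it equals $1/(4\lambda(1-\lambda))$, and is attained at $\rho=(1-\lambda)/\lambda$.

\section{Preliminary results}

\subsection{Branching random walk estimates}

We use three standard facts, see \cite{Shi} and \cite[Section 3]{BDZ}. A centered Gaussian random walk $(S_i)$ satisfies, for $b,z\ge0$,
\begin{equation}\label{eq:ballot}
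\P\Big(\min_{i\le l}S_i\ge-b,\ S_l+b\in[z,z+1]\Big)\le\frac{C(1+b)(1+z)}{(1+l)^{3/2}} .
\end{equation}
Let $\mathsf M_k$ be the maximum of generation $k$ of the $4$-ary branching random walk with $\mathcal N(0,\log2)$ steps. Then $\P(\mathsf M_k\ge m(k\log2)+y)\le C(1+y)e^{-2y}$ for $y\ge0$. Hence, for $0<\theta<2$,
\begin{equation}\label{eq:tail}
\P\big(\mathsf M_k\ge m(k\log2)+y\big)\le C_\theta e^{-\theta y},\qquad y\in\mathbb R .
\end{equation}
Finally, the expected maximum of generation $k$ of a binary branching random walk with $\mathcal N(0,\sigma^2)$ steps is asymptotic to $k\sigma\sqrt{2\log2}$.

\subsection{Conformal map estimates}

Fix a conformal map $f$ from $\D$ onto $D$. A dyadic arc $I$ of generation $k(I)$ has normalized length $|I|=2^{-k(I)}$. With $\zeta_I$ its midpoint, put
\[
z_I=(1-|I|)\zeta_I,\qquad Q_I=\{r\zeta:\zeta\in I,\ |I|/2<1-r\le|I|\},\qquad \ell_I=|I|\,|f'(z_I)| .
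\]
The sets $Q_I$ partition $\D$. By Koebe's theorems, the diameter of $f(Q_I)$ and its distance to $\partial D$ are comparable to $\ell_I$. There is $\alpha>0$ such that
\begin{equation}\label{eq:john}
c\,(|I|/|J|)^2\le\ell_I/\ell_J\le C(|I|/|J|)^\alpha\qquad\text{for }I\subset J .
\end{equation}
The lower bound is Koebe's distortion theorem. The upper bound holds in every John domain \cite[Section 5.2]{Pom}, and so in $D$.

Given finitely many points $\zeta_1,\dots,\zeta_q$ of the circle, call $I$ \emph{singular} if it lies within normalized distance $|I|$ of one of them. Each generation has boundedly many singular arcs, and the parent of a singular arc is singular. Let $\hat I$ be the smallest singular arc containing $I$, and set
\[
i(I)=k(\hat I),\qquad l(I)=k(I)-k(\hat I),\qquad w_I=|f'(z_I)/f'(z_{\hat I})| .
\]
Then $\ell_I=\ell_{\hat I}\,2^{-l(I)}w_I$. The next lemma is a form of a classical fact on Lipschitz domains, compare \cite{Kenig}.

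\begin{lemma}\label{lem:RH}
Let $p>0$ satisfy $p\arctan L(D)<\pi/2$. The points $\zeta_1,\dots,\zeta_q$ can be chosen so that, for all singular $J$ and all $l\ge0$,
\[
\sum_{I:\ \hat I=J,\ l(I)=l}2^{-l}w_I^p\le C .
\]
\end{lemma}

\begin{proof}
Cut $\partial D$ into $q$ graphs with Lipschitz constant $\tan\omega$, where $\omega<\pi/2$ and $p\omega<\pi/2$. We claim that
\begin{equation}\label{eq:factor}
f'(z)=c_0F(z)\prod_{i=1}^q(1-\bar\zeta_iz)^{-b_i},\qquad|\arg F|\le\omega,
\end{equation}
for some points $\zeta_i$ of the circle, real numbers $b_i$, and $c_0\in\mathbb C$.

Suppose first that $D$ is a polygon, and let the $\zeta_i$ be the preimages of the cut points. By the Schwarz--Christoffel formula, $\arg f'$ is a bounded harmonic function with boundary values $\vartheta(t)-t-\pi/2$. Here $\vartheta(t)$ is the direction of the side at $f(e^{it})$, and its jumps lie in $(-\pi,\pi)$. Along the $i$-th graph, $\vartheta$ therefore stays within $\omega$ of a constant. Let $\pi b_i$ be the increment of these constants at $\zeta_i$, so that $|b_i|\le2$ and $\sum b_i=2$. On the circle, the argument of the product in \eqref{eq:factor} has slope $-1$ and jumps by $\pi b_i$ at $\zeta_i$. The maximum principle gives \eqref{eq:factor}.

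In general, inscribe polygons in $\partial D$ with the cut points among their vertices. They are simple when the mesh is small, and their normalized Riemann maps converge to $f$ locally uniformly. Passing to a subsequence proves the claim.

If $I\ne\hat I$, then $I$ lies in a nonsingular child of $\hat I$. So each $|1-\bar\zeta_iz|$ has comparable values at $z_I$ and $z_{\hat I}$. Also, $|F|^p$ is comparable to the positive harmonic function $H=\re F^p$. Thus $w_I^p\le CH(z_I)/H(z_{\hat I})$. For $l\ge1$, the Poisson formula on the circle of radius $1-2^{-l}|J|$ and Harnack's inequality give $\sum2^{-l}H(z_I)\le CH(z_J)$, where the sum is over all $I\subset J$ with $|I|=2^{-l}|J|$.
\end{proof}

\subsection{The free field and a two-type branching random walk}

On a finite connected graph with vertex set $V$, let
\[
\cE(F)=\frac1{2\pi}\sum_{\text{edges }xy}(F(x)-F(y))^2 .
\]
The \emph{free field} $\phi$ has density proportional to $e^{-\cE(\phi)/2}$ on $\{\bar\phi=0\}$. Put $g_x=\Var\phi_x$ and $R(x,y)=\E(\phi_x-\phi_y)^2$. The latter is $2\pi$ times the effective resistance, and so is a metric.

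Return to $V=V_N$. Call a lattice point of $ND$ \emph{deep} if its distance to $\partial(ND)$ is at least a large constant $C_0$. For $x\in V$ let $x^*$ be a nearest deep point, and put
\[
z_x=f^{-1}(x^*/N),\qquad r_x=1/(N|f'(z_x)|).
\]
The following lemma is proved in the appendix.

\begin{lemma}\label{lem:cov}
Every $F:V\to\mathbb R$ satisfies $\overline{F^2}-\bar F^2\le C\cE(F)$. Moreover $\phi_x=h_x+\xi_0$, where $(h,\xi_0)$ is centered Gaussian, $\Var\xi_0\le C$, and
\[
\Cov(h_x,h_y)=\log\frac1{|z_x-z_y|\vee r_x}+\log\frac1{|1-\bar z_xz_y|}+O(1),\qquad x,y\in V .
\]
\end{lemma}

Let $V_I=\{x\in V:z_x\in Q_I\}$ and $j_I=\log(N\ell_I)$. From now on, sums over $I$ run over the arcs with $V_I\ne\emptyset$. For these arcs $j_I\ge1$ if $C_0$ is large, $k(I)\le Cn$ by \eqref{eq:john}, and $V_I$ has diameter at most $Ce^{j_I}$. Lemma \ref{lem:cov} gives
\begin{equation}\label{eq:var}
\Var h_x=j_I+2k(I)\log2+O(1),\qquad g_x=\Var h_x+O(\sqrt n),\qquad x\in V_I .
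\end{equation}

We now define the two-type walk. Type $1$ is a branching random walk $(Y_I)$ on the binary tree of dyadic arcs, with $\mathcal N(0,2\log2)$ steps. Each $I$ starts an independent type $2$ walk $\chi_I$, which is $4$-ary with $\mathcal N(0,\log2)$ steps. It is indexed by the dyadic subsquares of a square that contains $V_I$ and has side comparable to $e^{j_I}$. We continue it for a fixed number $k_1$ of generations beyond single vertices, and let $\chi_I(x)$ be the position of one chosen descendant of $x$. Set
\[
X_x=Y_I+\chi_I(x),\qquad x\in V_I .
\]

\begin{lemma}\label{lem:slepian}
If $k_1$ is large enough, then for all $W\subset V$, $t\in\mathbb R$ and $0<q<1$,
\[
\P\Big(\max_Wh\ge t\Big)\le2\,\P\Big(\max_WX\ge t\Big),\qquad
\E\Big(\sum_xe^{2h_x}\Big)^q\le2\,\E\Big(\sum_xe^{2X_x}\Big)^q .
\]
\end{lemma}

\begin{proof}
We compare covariances, as in \cite{BZ12}. For $x,y\in V_I$, Koebe's theorem gives $|z_x-z_y|\le Cr_x(1+|x-y|)$, so that
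\[
\Cov(h_x,h_y)\ge2k(I)\log2+j_I-\log(1+|x-y|)-C .
\]
If $x$ and $y$ belong to different arcs with last common ancestor $J$, then $\Cov(h_x,h_y)\ge2k(J)\log2-C$. Hence $\Cov(h_x,h_y)\ge\Cov(X_x,X_y)-C$ for $x\ne y$, while $c_x^2:=\Var X_x-\Var h_x\ge k_1\log2-C$. These constants do not depend on $k_1$.

Let $\xi$ be an independent standard normal variable. For large $k_1$, the field $h_x+c_x\xi$ has the same variances as $X$ and larger covariances. Apply the inequalities of Slepian and Kahane, and restrict to $\{\xi\ge0\}$. Kahane's inequality applies because the mixed second derivatives of $(\sum e^{2u_x})^q$ are nonpositive.
\end{proof}

\subsection{From the free field to the cover time}

Zhai \cite[Theorem 1.1]{Zhai}, sharpening Ding, Lee and Peres \cite{DLP}, proved the following. On a connected graph with $|E|$ edges, let $M=(2\pi)^{-1/2}\E\max\phi$ and let $R_*$ be the largest effective resistance. Then the cover time differs from $|E|M^2$ by more than $|E|(\sqrt{tR_*}M+tR_*)$ with probability at most $Ce^{-ct}$, with universal constants. For $V_N$ we have $|E|=2|V|+O(N)$ and $R_*\le Cn$. Therefore
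\begin{equation}\label{eq:zhai}
\sqrt{\pi\tau_N/|V_N|}=\E\max\phi+O_\P(\sqrt n).
\end{equation}

Theorem \ref{thm:sub} needs a bounded error. It is convenient to use the \emph{normalized walk}, which crosses each edge at rate $|V|/2\pi$. Its Dirichlet form for the uniform measure is $\cE$. Consider a sequence of connected graphs, possibly with multiple edges, satisfying the following conditions.
\begin{itemize}
\item[(H1)] $|V|\le CN^2$, $\ \overline{F^2}-\bar F^2\le C\cE(F)$ for all $F$, and $-C\sqrt n\le\Cov(\phi_x,\phi_y)\le Cn$ for all $x,y$.
\item[(H2)] For every $b$ there is $\kappa$ such that $\P(\#\{x:\phi_x\ge2n-b\log n\}\ge n^\kappa)\le1/n$ for large $N$.
\end{itemize}
By Lemma \ref{lem:cov}, $V_N$ satisfies (H1). Under (H1) the spectral gap is bounded below. So after time $Cn$, the normalized walk is within $o(1)$ of uniform in total variation, whatever its starting point.

\begin{proposition}\label{prop:upper}
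Assume (H1) and (H2), and fix $b>0$. There is $C$ with the following property. For $W\subset V$, $g\ge\max_Wg_x$ and $2n-b\log n\le a\le3n$, the normalized walk from any vertex satisfies
\[
\P\Big(W\text{ is not covered at time }\tfrac12(a^2+g\log n)+Cn\Big)\le C\,\P\Big(\max_W\phi\ge a-C\Big)+o(1).
\]
\end{proposition}

\begin{proposition}\label{prop:lower}
For every $D$, the cover time $\mathcal T_N$ of $V_N$ by the normalized walk satisfies
\[
\lim_{y\to\infty}\limsup_{N\to\infty}\P\big(\sqrt{2\mathcal T_N}\le a_N-y\big)=0 .
\]
\end{proposition}

Both propositions are proved in Section \ref{sec:iso}. Only $O(N)$ vertices of $V_N$ have degree less than $4$, and the walk mixes in time $Cn$. Hence it makes $\frac2\pi|V|(s+O_\P(n))$ jumps by time $s\le Cn^2$. Tightness from above or from below therefore passes from $\sqrt{2\mathcal T_N}-a_N$ to $\sqrt{\pi\tau_N/|V_N|}-a_N$.

\section{Lipschitz constant less than one}

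Assume here that $L(D)<1$. Proposition \ref{prop:upper} is less efficient where the variance is large, so we split $V$ into
\[
W_1=\{g_x\le n+n/\log n\},\qquad W_3=\{g_x>2.1n\},\qquad W_2=V\setminus(W_1\cup W_3).
\]
Let $V^T$ be the union of the sets $V_I$ with $k(I)\ge T$. These are the vertices whose ancestral line changes type after time $T$.

\begin{lemma}\label{lem:local}
Condition (H2) holds. Moreover:
\begin{enumerate}[(i)]
\item $\lim_{y\to\infty}\limsup_N\P(\max_V\phi\ge m(n)+y)=0$;
\item $\lim_{T\to\infty}\limsup_N\P(\max_{V^T}\phi\ge m(n)-y)=0$ for every $y$;
\item with probability tending to one, $\max_{W_2}\phi\le m(n)-\frac13\log n$ and $\max_{W_3}\phi\le m(n)-cn$.
\end{enumerate}
\end{lemma}

We first derive the theorem from the lemma.

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Tightness from below is Proposition \ref{prop:lower}. If $a=2n+O(\log n)$ and $g\le Cn$, the time $s$ in Proposition \ref{prop:upper} satisfies
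\[
\sqrt{2s}=a+\frac{g\log n}{4n}+O(1).
\]
We apply that proposition three times.
\begin{itemize}
\item For $W_1$ take $a=m(n)+y$ and $g=n+n/\log n$. Then $\sqrt{2s}\le a_N+y+C$ for large $N$, with $C$ independent of $y$. By (i), the probability that $W_1$ is not covered is small when $y$ is large.
\item For $W_2$ take $a=m(n)-0.3\log n$ and $g=2.1n$. Then $\sqrt{2s}=a_N-0.025\log n+O(1)$. By (iii), $W_2$ is covered with probability tending to one.
\item For $W_3$ take $g=Cn$ and $a=m(n)-b\log n$, with $b$ so large that $\sqrt{2s}\le a_N-\log n$. Again (iii) applies.
\end{itemize}
This proves \eqref{eq:conj}.

Next fix $y$, and apply the proposition to $W_1\cap V^T$ with $a=m(n)-y-C$. By (ii) and the last two items, $V^T$ is covered at time $(a_N-y)^2/2$ with probability tending to one, as $N\to\infty$ and then $T\to\infty$. Together with Proposition \ref{prop:lower}, this gives $\lim_T\limsup_N\P(x_N\in V^T)=0$. By \eqref{eq:john}, $V^T$ contains all vertices within $\varepsilon N$ of the boundary once $\varepsilon$ is small.
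\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Since $L(D)<1$, Lemma \ref{lem:RH} holds with some $p>2$. Choose $\theta\in(1,1.1]$ and $\eta>0$ with $2\theta+\eta<p$ and $3\eta<\alpha\log2$. By Lemma \ref{lem:slepian} and $\Var\xi_0\le C$, it is enough to estimate $X$. We abbreviate $i=i(I)$ and $l=l(I)$.

\textbf{Step 1} (A barrier for type $1$).
Put $S_I=2l\log2-(Y_I-Y_{\hat I})$ and
\[
\mathcal G_K=\{Y_{\hat I}\le K+\eta i\ \text{ and }\ S_I\ge-K-\eta i\ \text{ for all dyadic }I\}.
\]
For fixed $J$, the sum of $4^{-l}e^{Y_I-Y_J}$ over all descendants $I$ that are $l$ generations below $J$ is a martingale with mean one. Doob's inequality and a Gaussian tail bound give
\begin{equation}\label{eq:GK}
\P(\mathcal G_K^c)\le C\sum_{i\ge0}\Big(e^{-c(K+\eta i)^2/(1+i)}+e^{-K-\eta i}\Big)\xrightarrow[K\to\infty]{}0 .
\end{equation}

\textbf{Step 2} (The weight of a change of type at $I$).
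Let
\[
P_I(y)=\P\Big(\mathcal G_K,\ \max_{V_I}X\ge m(n)-y\Big),\qquad y\in\mathbb R .
\]
The definitions give
\[
Y_I+m(j_I)-m(n)=Y_{\hat I}-S_I+2\log(\ell_{\hat I}w_I)+\tfrac34\log(n/j_I).
\]
Tilting by $2^le^{-S_I}$ turns the values of $S$ along the line from $\hat I$ to $I$ into a centered Gaussian walk. Let $B=K+\eta i$. Since $\theta>1$, \eqref{eq:ballot} yields
\[
\E\big[e^{-\theta S_I};\mathcal G_K\big]\le C2^{-l}(1+B)e^{(\theta-1)B}(1+l)^{-3/2}.
\]
Conditioning on $Y$ and applying \eqref{eq:tail} to $\chi_I$, we obtain
\begin{equation}\label{eq:PI}
P_I(y)\le C_Ke^{\theta y}\,e^{2\eta i}\ell_{\hat I}^{2\theta}\;2^{-l}w_I^{2\theta}\;(1+l)^{-3/2}(n/j_I)^{3\theta/4}.
\end{equation}

\textbf{Step 3} (Summation).
Put $t_I=i+|\log w_I|$. By \eqref{eq:john}, $j_I=n-l\log2+O(1+t_I)$. Since $j_I\ge1$, it follows that
\[
1+|n-l\log2|\le Cj_I(1+i)(1+|\log w_I|).
\]
Also $\ell_{\hat I}\le C2^{-\alpha i}$, and $w^{2\theta}(1+|\log w|)e^{\eta|\log w|}\le C(1+w^p)$ for $w>0$. Hence \eqref{eq:PI} and Lemma \ref{lem:RH} give, after summing over the singular arcs,
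\[
\sum_{I:\,l(I)=l}e^{\eta t_I}P_I(y)\le C_Ke^{\theta y}\beta_l,\qquad
\beta_l=\frac1{(1+l)^{3/2}}\Big(\frac n{1+|n-l\log2|}\Big)^{3\theta/4}.
\]
As $3\theta/4<1$, we have $\sum_{T\le l\le Cn}\beta_l\le C((1+T)^{-1/2}+n^{-1/2})$. So, for $T\ge0$,
\begin{equation}\label{eq:sums}
\sum_{l(I)\ge T}P_I(y)\le C_Ke^{\theta y}\big((1+T)^{-1/2}+n^{-1/2}\big),\qquad
\sum_{t_I\ge T}P_I(y)\le C_Ke^{\theta y-\eta T}.
\end{equation}

We combine \eqref{eq:sums} with \eqref{eq:GK}, letting $K\to\infty$ last. Taking $T=0$ and $y\to-\infty$ proves (i). Since $k(I)\le l+t_I$, we also get (ii). For (iii), \eqref{eq:var} and $j_I\ge1$ show that
\[
g_x=n+l\log2+O(t_I+\sqrt n)\le2n+O(t_I+\sqrt n),\qquad x\in V_I .
\]
If $V_I$ meets $W_2$, then $l\vee t_I\ge cn/\log n$. With $y=0.4\log n$, both sums in \eqref{eq:sums} then tend to zero, because $0.4\theta<\frac12$. If $V_I$ meets $W_3$, then $t_I\ge cn$, and we may take for $y$ a small multiple of $n$.

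\textbf{Step 4} (Condition (H2)).
For singular $J$ let
\[
\Sigma_J=\sum_{I:\,\hat I=J}\ \sum_{x\in V_I}e^{2(X_x-Y_J)-4n}.
\]
We have $\E\sum_{x\in V_I}e^{2\chi_I(x)-4n}\le C\ell_I^4$. By subadditivity of the square root, Jensen's inequality and Lemma \ref{lem:RH},
\[
\E\Sigma_J^{1/2}\le C\sum_{I:\,\hat I=J}2^l\ell_I^2=C\ell_J^2\sum_{I:\,\hat I=J}2^{-l}w_I^2\le Cn\ell_J^2 .
\]
For $0<q<\min(\alpha,\frac12)$ it follows that
\[
\E\Big(\sum_xe^{2X_x-4n}\Big)^q\le\sum_{J\text{ singular}}2^{4q^2k(J)}(Cn\ell_J^2)^{2q}\le Cn^{2q}.
\]
By Lemma \ref{lem:slepian} and Markov's inequality,
\[
\P\big(\#\{x:h_x\ge2n-b\log n\}\ge n^\kappa\big)\le Cn^{q(2+2b-\kappa)}.
\]
Since $\P(|\xi_0|>\log n)=o(1/n)$, (H2) follows.
\end{proof}

\section{Lipschitz constant greater than one}

For $0<\rho<1$, form the Cantor set in $[0,1]$ that keeps, at each step, the two end intervals of relative length $2^{-1/\rho}$. Let $K_\rho$ be its image under $t\mapsto e^{it}$, and let $\nu_\rho$ be the natural probability measure on $K_\rho$. The function
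\[
\Phi_\rho(z)=\int\frac{\zeta+z}{\zeta-z}\,\nu_\rho(d\zeta)
\]
has positive real part in $\D$. An arc of length $r$ centered on $K_\rho$ has mass at least $c_\rho r^\rho$, so
\begin{equation}\label{eq:Phi}
\re\Phi_\rho((1-r)\zeta)\ge c_\rho r^{\rho-1},\qquad\zeta\in K_\rho,\ 0<r<1 .
\end{equation}
The examples rest on two lemmas, whose proofs close the section.

\begin{lemma}\label{lem:domain}
Let $f'=\Psi_1\Psi_2$, where $\Psi_1,\Psi_2$ are holomorphic and do not vanish in $\D$. Suppose that $|\arg\Psi_1|\le\omega$, that $\arg\Psi_2$ extends continuously to $\overline\D$, and that $\omega+\sup|\arg\Psi_2|<\pi/2$. Then $f$ maps $\D$ conformally onto a bounded Lipschitz domain $D$ with $L(D)\le\tan\omega$.
\end{lemma}

\begin{lemma}\label{lem:cantor}
For every $D$ there is $C_D$ with the following property. Let $k\ge1$ and $r=2^{-k/\rho}$. Suppose that $Nr|f'((1-r)\zeta)|\ge C_D$ for all $\zeta\in K_\rho$. Then
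\[
\E\max\phi\ge M_\rho(k)-C_D\sqrt k,
\]
where $M_\rho(k)$ depends only on $\rho$ and $k$, and $M_\rho(k)\sim2\sqrt\rho\,\log(1/r)$ as $k\to\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:super}]
(i) The lower bound follows from Proposition \ref{prop:lower}. Write $\lambda=\lambda(L(D))$, take $1<p<1/\lambda$, and put $\theta=\sqrt{p-1}$. Then $\theta<1$ and $2\theta\le p$. So \eqref{eq:tail} gives
\[
\E e^{\theta\max\chi_I}\le Ce^{2\theta j_I}\le C(N\ell_I)^p .
\]
By Lemma \ref{lem:RH} and \eqref{eq:john},
\[
\sum_I\E e^{\theta(Y_I-Y_{\hat I}+\max\chi_I)}\le C\sum_I2^{(p-1)l(I)}(N\ell_I)^p=CN^p\sum_I\ell_{\hat I}^p\,2^{-l(I)}w_I^p\le CnN^p .
\]
Only $O(n)$ singular arcs are involved, and each $Y_{\hat I}$ has variance $O(n)$. Hence $\max X\le(p/\theta+\varepsilon)n$ with probability tending to one. Lemma \ref{lem:slepian} and Gaussian concentration give $\limsup n^{-1}\E\max\phi\le p/\sqrt{p-1}$. As $p\uparrow1/\lambda$, the square of this bound tends to $1/(\lambda(1-\lambda))$. Now apply \eqref{eq:zhai}.

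(ii) Let $\lambda=\lambda(L)\in(\frac12,1)$ and $\rho=(1-\lambda)/\lambda$. Define $f$ by
\[
f'=\Phi_\rho^{\,\lambda},\qquad f(0)=0 .
\]
By Lemma \ref{lem:domain}, $D=f(\D)$ satisfies $L(D)\le\tan(\pi\lambda/2)=L$. By \eqref{eq:Phi},
\[
r|f'((1-r)\zeta)|\ge cr^\delta\quad\text{for }\zeta\in K_\rho,\qquad\text{where }\delta=1-\lambda(1-\rho)=2(1-\lambda).
\]
So Lemma \ref{lem:cantor} applies with $\log(1/r)=n/\delta+O(1)$, and
\[
\liminf_{N\to\infty}\frac{\E\max\phi}n\ge\frac{2\sqrt\rho}\delta=\frac1{\sqrt{\lambda(1-\lambda)}} .
\]
Together with \eqref{eq:zhai} and (i), this proves the convergence. It also forces $L(D)=L$, because $c_*(L')<c_*(L)$ for $L'<L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:domain}]
For some $\lambda<1$, the function $(f')^{1/\lambda}$ has positive real part. Hence $|f'(z)|\le C(1-|z|)^{-\lambda}$, and $f$ extends continuously to $\overline\D$. For $z\ne z'$ in $\overline\D$, the quotient $(f(z)-f(z'))/(z-z')$ is the mean of $f'$ along the segment from $z$ to $z'$. Its real part is positive, so $f$ is injective on $\overline\D$.

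If $z,z'$ lie on a short arc around $\zeta$, the argument of this quotient is within $\omega+\varepsilon$ of $\arg\Psi_2(\zeta)$. So all chords of the image arc make an angle of at most $\omega+2\varepsilon$ with a fixed direction. The image arc is therefore a graph with Lipschitz constant $\tan(\omega+2\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cantor}]
Let $\zeta$ range over the left endpoints of the $2^k$ arcs of generation $k$ in the construction of $K_\rho$. The points $z=(1-r)\zeta$ are at least $r/3$ apart. If $C_D$ is large, Koebe's theorem shows that the lattice point $x$ nearest to $Nf(z)$ is deep, and that $|z_x-z|\le r/12$.

Put $\sigma^2=\frac2\rho\log2$. Lemma \ref{lem:cov} gives $\Var h_x\ge\sigma^2k-C$. If the endpoints attached to $x\ne y$ have their last common ancestor in generation $i$, then
\[
|1-\bar z_xz_y|\ge|z_x-z_y|\ge c_\rho2^{-i/\rho}.
\]
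Therefore $\E(h_x-h_y)^2\ge2\sigma^2(k-i)-C-C_\rho$, where $C$ depends only on $D$ and $C_\rho$ only on $\rho$.

Add independent $\mathcal N(0,C+C_\rho)$ variables to these $2^k$ values of $h$. This raises the expected maximum by at most $\sqrt{2(C+C_\rho)k}$. By the Sudakov--Fernique inequality, the new expected maximum is at least that of the binary branching random walk with $\mathcal N(0,\sigma^2)$ steps. The latter is asymptotic to $k\sigma\sqrt{2\log2}=2\sqrt\rho\log(1/r)$. Finally, $\E\max\phi=\E\max h$.
\end{proof}

\section{Lipschitz constant equal to one}

We superpose Cantor sets whose dimensions tend to one. Each of them receives an exponent slightly above $\frac12$, but only down to a positive scale.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
For $i\ge1$ let $\varepsilon_i=4^{-i}$ and $\rho_i=1-\varepsilon_i$. Let $r_i=2^{-k_i/\rho_i}$, where the integers $k_i$ are chosen below, and let $t_i=\log(1/r_i)$. Put
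\[
\Phi=1+\sum_{i\ge1}2^{-i}\Phi_{\rho_i},\qquad f'(z)=\Phi(z)^{1/2}\prod_{i\ge1}\Phi((1-r_i)z)^{\varepsilon_i}.
\]
The product converges locally uniformly in $\D$. Its argument is a uniformly convergent series of continuous functions on $\overline\D$, and is bounded by $\pi/6$. Lemma \ref{lem:domain} with $\omega=\pi/4$ shows that $D=f(\D)$ is a Lipschitz domain with $L(D)\le1$.

Since $|\Phi|\ge1$, \eqref{eq:Phi} gives
\[
r_i|f'((1-r_i)\zeta)|\ge c_ie^{-\delta_it_i}\quad\text{for }\zeta\in K_{\rho_i},\qquad\delta_i=1-\tfrac12\varepsilon_i-\varepsilon_i^2,
\]
where $c_i$ does not depend on the sequence $(k_j)$. Also $2\sqrt{\rho_i}\ge2\delta_i+\varepsilon_i^2$. We can therefore choose $k_i\ge i$ so large that
\[
c_ie^{\sqrt{t_i}}\ge i,\qquad M_{\rho_i}(k_i)\ge2\delta_it_i+t_i^{2/3}.
\]
Let $N_i=\lceil\exp(\delta_it_i+\sqrt{t_i})\rceil$. For large $i$, Lemma \ref{lem:cantor} applies with $N=N_i$, and gives
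\[
\E\max\phi-2\log N_i\ge t_i^{2/3}-C\sqrt{t_i}.
\]
The claim follows from \eqref{eq:zhai}. Theorem \ref{thm:sub} then rules out $L(D)<1$.
\end{proof}

\section{An isomorphism and proofs of Propositions \ref{prop:upper} and \ref{prop:lower}}\label{sec:iso}

\subsection{Proof of Proposition \ref{prop:upper}}

In the next two lemmas the normalized walk starts from a uniform vertex and is independent of $\phi$. Let $\cL_s(x)$ be $|V|$ times the time it spends at $x$ up to time $s$, so that $\overline{\cL_s}=s$.

The first lemma is a relative of the second Ray--Knight theorem. It belongs to the family of identities described by Bauerschmidt, Helmuth and Swan \cite{BHS}, and we claim no novelty for it.

\begin{lemma}\label{lem:iso}
For every measurable $\Psi:[0,\infty)^V\to[0,\infty)$,
\[
\int_0^\infty\E\Psi(2\cL_s+\phi^2)\,ds=\int_0^\infty\E\Psi\big((\sqrt{2s}+\phi)^2\big)\,ds .
\]
\end{lemma}

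\begin{proof}
By uniqueness of Laplace transforms, we may take $\Psi(u)=\exp(-\frac12\sum\gamma_xu_x)$ with all $\gamma_x>0$. Let $G$ be the inverse of the matrix of the form $\cE(F)+\sum\gamma_xF(x)^2$, and let $v=|V|^{-2}\sum_{x,y}G(x,y)$. The Feynman--Kac formula gives $\int_0^\infty\E\Psi(2\cL_s)\,ds=v$. So the left side equals $v\,\E\Psi(\phi^2)$.

As a function of $A\in\mathbb R$, $\E\Psi((A+\phi)^2)$ is proportional to the density of the average of a centered Gaussian vector with covariance $G$. It therefore equals $e^{-A^2/2v}\E\Psi(\phi^2)$. Put $A=\sqrt{2s}$ and integrate.
\end{proof}

The second lemma compares two ways of selecting a point from a given set. It assumes nothing about the shape of the set.

\begin{lemma}\label{lem:compare}
Assume (H1) and fix $\kappa$. Let $A\subset V$ satisfy $|A|\le n^\kappa$ and $n/2\le g_x\le g$ for $x\in A$. Then, for large $N$,
\[
\P\big(A\text{ is not covered at time }\tfrac12g\log n\big)\le C_\kappa\,\P(\exists x\in A:|\phi_x|\le1).
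\]
\end{lemma}

\begin{proof}
Write $t=\frac12g\log n$, and let $q$ be the probability on the right.

\textbf{Step 1} (Sets of small diameter).
For any $F$ we have $|F(x)-\bar F|\le(g_x\cE(F))^{1/2}$. By (H1) and the Cauchy--Schwarz inequality, for $\gamma>0$,
\[
\overline{F^2}\le\big(|F(x)|+(g_x\cE(F))^{1/2}\big)^2+C\cE(F)\le(g_x+C+\gamma^{-1})\big(\cE(F)+\gamma F(x)^2\big).
\]
The Feynman--Kac formula and the spectral theorem now give
\begin{equation}\label{eq:FK}
\E e^{-\gamma\cL_s(x)}\le\exp\Big(-\frac s{g_x+C+\gamma^{-1}}\Big),\qquad s\ge0,\ x\in V .
\end{equation}
Let $A'\subset A$ have $R$-diameter at most $k$, where $k\ge1$, and fix $x\in A'$. Starting from $x$, the local time at $x$ before the first visit to $y$ is exponential with mean $R(x,y)$. Take $v=(\kappa+1)k\log n$ and $\gamma=(kn)^{-1/2}$. Splitting according to whether $\cL_t(x)>v$, we get
\begin{equation}\label{eq:small}
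\P(A'\text{ is not covered at time }t)\le n^\kappa e^{-v/k}+e^{\gamma v}\E e^{-\gamma\cL_t(x)}\le2n^{-1/2+C_1\sqrt{k/n}} .
\end{equation}
Fix $\varepsilon>0$ with $C_1\sqrt{6\varepsilon}\le0.45$.

\textbf{Step 2} (A sparse subset).
The function $y\mapsto\Cov(\phi_x,\phi_y)$ is strictly subharmonic off $x$. Hence $\sigma:=\Cov(\phi_x,\phi_y)\le g_x\wedge g_y$. For $x,y\in A$ we claim that $g_xg_y-\sigma^2\ge cnR(x,y)$. If $\sigma\ge n/4$, this follows from the identity
\[
g_xg_y-\sigma^2=(g_x-\sigma)(g_y-\sigma)+\sigma R(x,y).
\]
Otherwise $|\sigma|\le n/4$ by (H1), and the left side is at least $cn^2$. Consequently
\begin{equation}\label{eq:pair}
\P(|\phi_x|\le1,\ |\phi_y|\le1)\le C(nR(x,y))^{-1/2},\qquad x\ne y .
\end{equation}

Let $B$ be a maximal subset of $A$ with the following two properties. Its points are at mutual $R$-distance at least $n^{0.9}$. Every $R$-ball of radius $\varepsilon n$ contains at most $\lfloor n^{0.45}\rfloor$ of its points. For $Z=\#\{x\in B:|\phi_x|\le1\}$ we have $\E Z\ge c|B|/\sqrt n$. By \eqref{eq:pair},
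\[
\E Z^2\le\frac{C|B|}{\sqrt n}\Big(2+\frac{|B|}{\sqrt{\varepsilon n}}\Big).
\]
The second moment inequality gives $q\ge c\min(|B|/\sqrt n,\sqrt\varepsilon)$. If $q\ge c\sqrt\varepsilon$, there is nothing to prove. So assume that $|B|\le Cq\sqrt n$.

\textbf{Step 3} (Covering $A$).
Call a ball of radius $\varepsilon n$ \emph{full} if it contains $\lfloor n^{0.45}\rfloor$ points of $B$. By maximality, each point of $A$ is within $n^{0.9}$ of $B$ or lies in a full ball. A maximal disjoint family of full balls has at most $2|B|n^{-0.45}$ members, and their triples cover all full balls.

Thus $A$ is a union of $|B|$ sets of diameter at most $2n^{0.9}$, and of at most $2|B|n^{-0.45}$ sets of diameter at most $6\varepsilon n$. By \eqref{eq:small}, the probability that $A$ is not covered is at most $C|B|/\sqrt n\le Cq$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
After discarding a time $Cn$, we may assume that the walk starts from a uniform vertex. Let $U$ be the set of vertices of $W$ that are unvisited at time $s_0=a^2/2+n$, and let $Z=\#\{x\in U:|\phi_x|\le1\}$.

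By (H1), $(\overline{\phi^2})^{1/2}$ has mean $O(\sqrt n)$ and is $C$-Lipschitz for the norm $\cE^{1/2}$. Gaussian concentration gives $\P(\overline{\phi^2}>C_2n)\le e^{-n}$ for some $C_2$. For $k\ge1$, apply Lemma \ref{lem:iso} to the indicator of
\[
\big\{u:\ \#\{x\in W:u_x\le1\}\ge k,\quad a^2\le\bar u\le a^2+(C_2+2)n\big\}.
\]
Keeping only $s\in[s_0-n,s_0]$ shows that the left side is at least $n(\P(Z\ge k)-e^{-n})$. On the right side $\bar u=2s+\overline{\phi^2}$. Given $\phi$, the admissible values of $s$ form an interval of length at most $Cn$, and they satisfy $\sqrt{2s}\ge a-C$ if $\overline{\phi^2}\le C_2n$. Since $\phi$ is symmetric, we obtain
\begin{equation}\label{eq:transfer}
\P(Z\ge k)\le C\,\P\big(\#\{x\in W:\phi_x\ge a-C\}\ge k\big)+Ce^{-n}.
\end{equation}

We check that $U$ satisfies the hypotheses of Lemma \ref{lem:compare} with probability $1-o(1)$. Let $\kappa$ be given by (H2) for $b+1$. We have $Z\le|U|$ and $\E[Z\mid U]\ge c|U|/\sqrt n$. So $\P(Z\ge n^\kappa\mid U)\ge c/\sqrt n$ whenever $|U|>n^{\kappa+1}$. With \eqref{eq:transfer}, this gives
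\[
\P(|U|>n^{\kappa+1})\le C/\sqrt n .
\]
Next, letting $\gamma\to\infty$ in \eqref{eq:FK} shows that a vertex with $g_x<n/2$ lies in $U$ with probability at most $N^{-3}$.

Now wait for a further time $Cn$. Up to an error $o(1)$, the walk is then uniform and independent of $U$. By Lemma \ref{lem:compare}, the probability that it fails to cover $U$ in the next $\frac12g\log n$ units of time is at most $C\,\P(Z\ge1)+o(1)$. It remains to apply \eqref{eq:transfer} with $k=1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

\begin{proof}
Let $U$ be a small disc centered at the origin. Identify $U_N$ with a lattice translate of itself that lies well inside $V_N$ and avoids the starting vertex. Fix $\varepsilon>0$.

\textbf{Step 1} (The wired walk misses an interior point).
The free field of $\widehat U_N$ is $h^0-\overline{h^0}$, where $h^0$ is the field that vanishes at the boundary vertex. We have $0\le\Cov(h^0_x,h^0_y)\le n+C$ and $\Var\overline{h^0}\le C$. So (H1) follows from the Dirichlet Poincar\'e inequality, and (H2) from a first moment bound.

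By \cite[Lemma 3.8]{BDZ}, for each $y$ and each $W\subset U_N$,
\[
\P\Big(\max_Wh^0\ge m(n)-y\Big)\le C_y(|W|/N^2)^{1/2}.
\]
That lemma is stated for a square. It passes to a subdomain, with a factor $2$, by the Gibbs--Markov property.

By \eqref{eq:wired}, we can choose $y$ so that the normalized wired walk has not covered $\widehat U_N$ at time $s=(a_N-y)^2/2$, with probability at least $1-\varepsilon$. Apply Proposition \ref{prop:upper} to a thin annulus along the boundary. It yields a concentric disc $B\Subset U$ such that, for large $N$,
\begin{equation}\label{eq:inner}
\P(\text{the wired walk has not covered }B_N\text{ at time }s)\ge1-2\varepsilon .
\end{equation}

\textbf{Step 2} (Excursions).
Choose a concentric disc $B'$ with $B\Subset B'\Subset U$. Constants may now depend on these discs. This step applies both to the wired walk and to the walk on $V_N$. An \emph{excursion} starts when the walk enters $B_N$ and ends when it next reaches the outer boundary $\partial B'_N$. Let $z_0$ be the first point of $\partial B'_N$ visited, and $z_i$ the endpoint of the $i$-th excursion.

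By time reversal, the stationary walk starts excursions from $u\in B_N$ at rate
\[
e(u)=\frac1{2\pi}\sum_{u'\sim u}\P_{u'}(\text{the walk reaches }\partial B'_N\text{ before }B_N).
\]
This rate is the same in both graphs, and $e_*=\sum_ue(u)$ lies in $[c,C]$. Let $\mu$ be the law of the discrete path of an excursion started from $e/e_*$. Given the past, the $i$-th excursion has a density $q(z_{i-1},u)$ with respect to $\mu$, where $u$ is its starting point and
\[
q(z,u)=\frac{e_*}{e(u)}\,\P_z(\text{the walk enters }B_N\text{ at }u).
\]
If $\sigma$ is the stationary law of $(z_i)$, then $\sum_z\sigma(z)q(z,u)=1$. The function $q(\cdot,u)$ is harmonic in an annulus of width $cN$ around $\partial B'_N$. By Harnack's inequality and the gradient estimate,
\begin{equation}\label{eq:q}
c\le q(z,u)\le C,\qquad|q(z,u)-q(z',u)|\le C|z-z'|/N,\qquad z,z'\in\partial B'_N .
\end{equation}
In particular, the chain $(z_i)$ satisfies Doeblin's condition uniformly in $N$.

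The time between the ends of consecutive excursions has a bounded second moment. Indeed, by (H1) the hitting time of $B_N$ from a uniform vertex has an exponential tail. To start instead from $z\in\partial B'_N$, wait until the walk leaves the disc of radius $cN$ around $z$. The second moment of the remaining time is harmonic in that disc, and the mean value inequality bounds it. With Doeblin's condition, it follows that for $k$ of order $n^2$,
\begin{equation}\label{eq:clock}
\text{the $k$-th excursion ends at time }k/e_*+O_\P(n).
\end{equation}

\textbf{Step 3} (Coupling).
We use the soft local times of Popov and Teixeira \cite[Section 4]{PT}; see \cite{CT,CP} for similar comparisons. Let $\Pi$ be a Poisson process of pairs $(\omega,v)$, with intensity $\mu(d\omega)\,dv$ on $\{v>0\}$. From $\Pi$ one can construct the sequence of excursions, together with i.i.d.\ standard exponential variables $\xi_i$ independent of that sequence, with the following property. The first $k$ excursions are exactly the paths $\omega$ with $(\omega,v)\in\Pi$ and $v\le G_k(\omega(0))$, where
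\[
G_k(u)=\sum_{i=1}^k\xi_i\,q(z_{i-1},u).
\]
Now $G_k(u)-k$ is the integral of $q(\cdot,u)$ against the signed measure $\sum_{i\le k}\xi_i\delta_{z_{i-1}}-k\sigma$. By Doeblin's condition, the mass that this measure gives to any fixed set is $O(\sqrt k)$ in $L^2$. Order the $O(N)$ points of $\partial B'_N$ by angle and sum by parts, using \eqref{eq:q}. This gives
\begin{equation}\label{eq:slt}
\E\sup_u|G_k(u)-k|\le C\sqrt k .
\end{equation}

Build the excursions of both walks from the same $\Pi$. By \eqref{eq:clock} and \eqref{eq:slt}, for large $K$ the following two statements hold together with probability at least $1-\varepsilon$. By time $s$, the wired walk has completed all excursions with $v\le e_*(s-Kn)$. By time $s-2Kn$, the walk on $V_N$ has started only such excursions.

With \eqref{eq:inner}, this gives $\P(\mathcal T_N>s-2Kn)\ge1-3\varepsilon$. Since $\sqrt{2(s-2Kn)}=a_N-y-K+o(1)$, the proof is complete.
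\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:cov}}

Let $d(w)=\dist(w,\partial(ND))$, $\psi(w)=f^{-1}(w/N)$ and
\[
\cD(u,u')=\frac1{2\pi}\int_{ND}\nabla u\cdot\nabla u' .
\]
We write $\cD(u)=\cD(u,u)$, and $\cE(\cdot,\cdot)$ for the bilinear form of $\cE$.

\textbf{Step 1} (The lattice near the boundary).
In a Lipschitz chart, $d$ increases along upward vertical lines and is comparable to the height above the graph. So every point of $ND$ is at bounded distance from a deep point. Also, two deep points at bounded distance are joined by a lattice path of bounded length on which $d\ge C_0-2$. For large $N$ the deep points thus lie in one component, which is $V$.

We claim that each $x\in V$ is at bounded graph distance from a deep point. Follow a self-avoiding path in $V$ from $x$ to its first deep vertex. If this path is longer than a large constant, then a piece $\gamma$ of it, at bounded graph distance from $x$ and of bounded length, crosses a vertical slab of width $10$ in a chart. Within the slab, $\gamma$ separates the region above it from the complement of $ND$. Start from a deep point above $\gamma$, and descend along a lattice path close to the middle of the slab until it meets $\gamma$. Each earlier vertex is at distance at least $1$ from $\gamma$. It is therefore at distance more than $1$ from the complement, and belongs to $D_N$. This proves the claim.

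Hence vertices of $V$ at bounded Euclidean distance are at bounded graph distance.

\textbf{Step 2} (Interpolation).
Extend $F:V\to\mathbb R$ to $\mathbb Z^2$ by its value at a nearest vertex of $V$. Cut each unit square along a diagonal, and let $\tilde F$ be the piecewise linear interpolation. On each triangle, $\int|\nabla\tilde F|^2$ is half the sum of the squared increments along the two legs. Each lattice edge is a leg of two triangles. By Step 1,
\begin{equation}\label{eq:FE}
|\cE(F,F')-\cD(\tilde F,\tilde F')|\le C\cE_\partial(F)^{1/2}\cE_\partial(F')^{1/2},
\end{equation}
where $\cE_\partial$ counts only the edges within a suitable bounded distance of the boundary. In particular $\cD(\tilde F)\le C\cE(F)$.

For a constant $b$, Step 1 also gives $\sum_x(F(x)-b)^2\le C\int_{ND}(\tilde F-b)^2+C\cE(F)$. The Poincar\'e inequality in $D$ now proves the first assertion of the lemma.

Let $\mu$ be the probability measure $\pi^{-1}|\psi'|^2dw$ on $ND$, and fix a disc $B\Subset D$. Use the Poincar\'e inequalities in $\D$ and in $D$. They show that each of the constants $\mu(\tilde F)$ and $\bar F$ is within $C\cE(F)^{1/2}$ of $\tilde F$, in the normalized $L^2$ norm of $NB$. Hence $|\mu(\tilde F)-\bar F|\le C\cE(F)^{1/2}$, and $\xi_0:=\mu(\tilde\phi)$ has bounded variance. For $h=\phi-\xi_0$ we have $\Cov(h_x,h_y)=\cE(H_x,H_y)$, where $H_x$ solves
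\[
\cE(H_x,F)=F(x)-\mu(\tilde F)\qquad\text{for all }F .
\]

\textbf{Step 3} (Continuum potentials).
Let $u_x=v_x\circ\psi$, where
\[
v_x(z)=-\log(|z-z_x|\vee r_x)-\log|1-\bar z_xz|+\tfrac12|z|^2 .
\]
The normal derivative of $v_x$ vanishes on the unit circle. Green's formula gives
\begin{equation}\label{eq:green}
\cD(u_x,u)=\nu_x(u)-\mu(u),
\end{equation}
where $\nu_x$ is the pull-back by $\psi$ of the uniform law on $\{|z-z_x|=r_x\}$. If $C_0$ is large, $\nu_x$ is supported within distance $2$ of $x^*$. We have
\[
|\nabla u_x|\le C\Gamma,\qquad\Gamma(w):=\frac{|\psi'(w)|}{|\psi(w)-z_x|\vee r_x},
\]
and we claim that
\begin{equation}\label{eq:layer}
\int_{ND}\frac{\Gamma(w)^2}{1+d(w)}\,dw=\int_\D\frac{dz}{(|z-z_x|\vee r_x)^2\,(1+d(Nf(z)))}\le C .
\end{equation}

The disc $|z-z_x|\le\frac12(1-|z_x|)$ contributes at most $C\log d(x^*)/d(x^*)$. Consider next the region $\varrho/2<|z-z_x|\le\varrho$, where $\varrho=2^i(1-|z_x|)$ and $i\ge0$. For $t\le1$, its part with $1-|z|<t\varrho$ has area at most $Ct\varrho^2$. On the rest, $d(Nf(z))\ge ct^22^{\alpha i}$. To see this, use the upper bound in \eqref{eq:john} to pass from $z_x$ up to scale $\varrho$, and the lower bound to come down to $z$. With $t=2^{-\alpha i/3}$, the region contributes at most $C2^{-\alpha i/3}$. Summing over $i$ proves \eqref{eq:layer}.

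Put $d_x(w)=\min(d(w),1+|w-x^*|)$. Where $d\ge C_0/2$, Koebe's theorems give $\Gamma\le C/d_x$, and show that $\Gamma$ varies by a bounded factor over unit distances. If moreover $|w-x^*|\ge5$, the chain rule gives $|\nabla^2u_x|\le C\Gamma/d_x$.

Define $U_x(y)=u_x(y^*)$ for $y\in V$. By Step 1, $U_x$ has bounded increments along edges, and
\begin{equation}\label{eq:err}
\cE_\partial(U_x)+\cD(u_x-\tilde U_x)\le C+C\int_{\{d\le C\}}\Gamma^2+C\int_{\{d\ge C_0/2\}}\frac{\Gamma^2}{d_x^2}\le C .
\end{equation}
The last inequality follows from \eqref{eq:layer} and the integrability of $(1+|w-x^*|)^{-4}$.

\textbf{Step 4} (Comparison).
By \eqref{eq:FE}, \eqref{eq:err} and \eqref{eq:green}, for all $F$,
\[
\cE(U_x,F)=\cD(u_x,\tilde F)+O(\cE(F)^{1/2})=\cE(H_x,F)+O(\cE(F)^{1/2}).
\]
Taking $F=U_x-H_x$ gives $\cE(U_x-H_x)\le C$. Now write
\begin{align*}
\cE(H_x,H_y)&=\cE(H_x-U_x,H_y-U_y)+\cE(H_x,U_y)+\cE(U_x,H_y)-\cE(U_x,U_y),\\
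\cD(u_x,u_y)&=\cD(u_x-\tilde U_x,u_y-\tilde U_y)+\cD(u_x,\tilde U_y)+\cD(\tilde U_x,u_y)-\cD(\tilde U_x,\tilde U_y).
\end{align*}
The first terms on the right are bounded. The second terms differ by $U_y(x)-\nu_x(\tilde U_y)=O(1)$, and the same holds for the third terms by symmetry. The last terms differ by $O(1)$, by \eqref{eq:FE} and \eqref{eq:err}. Since $\mu(u_x)=O(1)$, we conclude that
\[
\Cov(h_x,h_y)=\cD(u_x,u_y)+O(1)=\nu_y(u_x)+O(1)=v_x(z_y)+O(1).\qquad\qed
\]

\end{document}
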